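\documentclass[12pt]{article}
\usepackage{amsmath,latexsym,amssymb}
\usepackage[mathscr]{eucal}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}

\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cX}{\mathscr{X}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Classification of strongly self-absorbing actions of countable groups on the injective factor of type II$_1$}
\author{Claude}
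\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the strongly self-absorbing actions of an arbitrary countable group on the injective factor of type II$_1$. The weak equivalence class of the Koopman representation is a complete invariant for cocycle conjugacy, and we determine its range. This follows from a spectral criterion which decides when an action on a II$_1$ factor absorbs a given action on the injective one. No amenability of the group is assumed, and no Rohlin towers are used.
\end{abstract}

\section{Introduction}\label{sec:intro}

The classification of group actions on injective factors began with the work of A. Connes on single automorphisms \cite{Co-outer}. On the injective factor $R$ of type II$_1$, it was extended to finite groups by V. F. R. Jones \cite{J-finite} and to discrete amenable groups by A. Ocneanu \cite{Ocn}. The classification on all injective factors was completed in \cite{KtST}. T. Masuda gave a unified proof in \cite{M-unif}, and in \cite{M-groupoid} he classified outer actions of discrete amenable groupoids. Flows on $R$ have recently been treated by Houdayer-Marrakchi \cite{HM}.

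Amenability cannot simply be removed from these theorems. Every non-amenable group has outer actions on $R$ which are not outer conjugate \cite{J-converse}, and in fact uncountably many \cite{BrVa}. The known classification results for such groups are rigidity theorems for special families, such as Bernoulli shifts \cite{Po-Bernoulli}. One may therefore ask which actions of a general group can be classified from abstract hypotheses, as in Ocneanu's theorem, and by what invariant.

The natural candidates are the strongly self-absorbing actions, introduced by G. Szab\'o \cite{Sz} for C$^*$-algebras and by Szab\'o-Wouters \cite{SzWo} for $R$. They include all outer actions of amenable groups, and the product type minimal actions of compact groups restricted to dense subgroups. By \cite{SzWo}, such an action is absorbed by another action precisely when it embeds equivariantly into the central sequence algebra. For amenable groups one produces these embeddings by Rohlin type theorems, which are not available in general.

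In this paper we show that, for every countable group $G$, the strongly self-absorbing actions of $G$ on $R$ are classified up to cocycle conjugacy by the weak equivalence class of the Koopman representation. We also determine which classes occur. The main step is Theorem \ref{thm:absorb}: an action $\beta$ on a II$_1$ factor $M$ absorbs an action $\alpha$ on $R$ if and only if $\alpha$ is weakly compact in the sense of Ozawa-Popa \cite{OzPo}, the fixed point algebra of $M_\omega$ is non-commutative, and the Koopman representation of $\alpha$ is weakly contained in $L^2(M_\omega)$. Thus weak compactness of the action takes the place of amenability of the group, and a spectral condition takes the place of central freeness.

For amenable groups we recover Ocneanu's uniqueness theorem. For other groups we obtain the following consequences.
\begin{itemize}
\item Two compactifications of $G$ give cocycle conjugate product type actions if and only if their duals have the same closure in $\widehat G$. For groups with property (T), these are all the strongly self-absorbing actions.
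\item A free group of finite rank has a comeager cocycle conjugacy class of actions on $R$. It comes from the profinite completion.
\item For free products of amenable groups, weakly compact $G$-kernels which absorb a universal model are classified by $H^3(G,\mathbb T)$.
\end{itemize}
We only treat groups and factors of type II$_1$. The groupoid and type III versions of \cite{M-groupoid} are not extended here.

Our method goes back to the proofs that injectivity implies hyperfiniteness, by Connes \cite{Co-inj} and U. Haagerup \cite{Haa}. From the former we take the compression to almost invariant subspaces, and from the latter the idea of combining many small intertwiners by a random sum. There are two new points.

The first is that the random coefficients transform under $G$ so as to cancel the transformation of the intertwiners. The sum is then invariant, although no averaging over $G$ is possible. Since the coefficients are free circular elements, the polar part of the sum is a unitary.

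The second is that such coefficients can be found in $M_\omega$ from spectral information alone. Here we use standard central limit constructions, cf. \cite{Sp}, \cite{VDN}. For amenable groups and actions, related ideas occur in the use of almost invariant elements and weak containment of correspondences in \cite{HM}, and in the use of Gaussian variables for equivariant absorption in \cite{Gar}.

In \S \ref{sec:pre} we define the invariant and state the two main theorems. In \S \ref{sec:central} we prepare results on central sequences, and in \S \ref{sec:class} we prove the absorption theorem and the completeness of the invariant. In \S \ref{sec:model} we construct model actions and discuss examples. The Appendix concerns $G$-kernels.

\section{Preliminaries on actions and their invariants}\label{sec:pre}

We fix a countable discrete group $G$ and a free ultrafilter $\omega$ on $\mathbb N$. Finite von Neumann algebras carry a faithful normal tracial state $\tau$, which is preserved by all actions and embeddings. The unit ball of $P$ is $(P)_1$, and $\dist$ refers to $\|\cdot\|_2$. On operators on a Hilbert space, $\|\cdot\|_{\Tr}$ and $\|\cdot\|_{\HS}$ are the non-normalized trace and Hilbert-Schmidt norms.

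A \emph{$G$-algebra} is a finite von Neumann algebra with separable predual and an action of $G$. We write $g\cdot x$ for the action when it is clear, also on tensor products and ultraproducts. We denote by $R_0$ a copy of $R$ with the trivial action. The Koopman representation of an action $\sigma$ on $P$ is the representation $\kappa_\sigma$ on $L^2(P)$, constants included. An action $\beta$ on a II$_1$ factor $M$ induces an action $\beta_\omega$ on $M_\omega=M'\cap M^\omega$.

For a unitary representation $\rho$, let $\rho^\infty$ be its countably infinite multiple. We write $\rho\prec\rho'$ for weak containment and $\rho\sim\rho'$ for weak equivalence \cite{BHV}. Thus $\rho\prec\rho'$ means that the matrix coefficients of any finite family of vectors of $\rho^\infty$ are pointwise limits of those of families of vectors of $\rho'^\infty$. We always have $\kappa_{\beta_\omega}\prec\kappa_\beta$.

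\begin{df}[\cite{SzWo}]\label{df:absorb}
Let $\beta$ be an action on a II$_1$ factor $M$ with separable predual, and $\alpha$ an action on $R$. We say that $\beta$ absorbs $\alpha$ if there are an isomorphism $\Theta:M\to M\otimes R$ and unitaries $W_k\in M\otimes R$ such that the limits
\[
\Theta(y)=\lim_k W_k(y\otimes 1)W_k^*,\qquad c_g=\lim_k W_k(\beta_g\otimes\alpha_g)(W_k^*)
\]
exist in $\|\cdot\|_2$ for $y\in M$ and $g\in G$. We say that $\alpha$ is strongly self-absorbing if it absorbs itself.
\end{df}

In this situation $c$ is a 1-cocycle and $\Theta\circ\beta_g\circ\Theta^{-1}=\Ad c_g\circ(\beta_g\otimes\alpha_g)$. Hence $\beta$ is cocycle conjugate to $\beta\otimes\alpha$.

\begin{df}[\cite{OzPo}]\label{df:wc}
An action $\alpha$ on $R$ is weakly compact if $B(L^2(R))$ has a state which is invariant under $\Ad u$ for all $u\in U(R)\cup\kappa_\alpha(G)$.
\end{df}

\begin{thm}\label{thm:absorb}
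Let $\beta$ be an action of $G$ on a II$_1$ factor $M$ with separable predual, and $\alpha$ an action of $G$ on $R$. Then $\beta$ absorbs $\alpha$ if and only if the following conditions hold.\\
$(\mathrm{i})$ $\alpha$ is weakly compact.\\
$(\mathrm{ii})$ The fixed point algebra $(M_\omega)^G$ is non-commutative.\\
$(\mathrm{iii})$ $\kappa_\alpha\prec\kappa_{\beta_\omega}$.
\end{thm}

The case $\beta=\alpha$ characterizes strongly self-absorbing actions. We now describe the range of their invariant.

A \emph{compression} of $\rho$ is a function $u:G\to M_n(\mathbb C)$ of the form $(u_g)_{ij}=\langle\rho^\infty(g)\xi_j,\xi_i\rangle$, where $\xi_1,\dots,\xi_n$ are orthonormal. If $p$ is the projection onto their span, then
\begin{equation}\label{eq:defect}
n^{-1}\|(1-p)\rho^\infty(g)p\|_{\HS}^2=1-\|u_g\|_2^2 .
\end{equation}
A \emph{F\o lner sequence} for $\rho$ is a sequence $u=(u^{(k)})$ of compressions, of sizes $n_k$, with $\|u^{(k)}_g\|_2\to1$ for all $g$. By (\ref{eq:defect}), it defines a homomorphism $g\mapsto u_g$ into the unitary group of $\prod_\omega M_{n_k}(\mathbb C)$. We denote the action $g\mapsto\Ad u_g$ on this ultraproduct by $\Ad u$.

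\begin{df}\label{df:admissible}
A non-zero unitary representation $\rho$ of $G$ on a separable Hilbert space is admissible if\\
$(\mathrm{A1})$ $1\prec\rho$, $\bar\rho\prec\rho$ and $\rho\otimes\rho\prec\rho$, and\\
$(\mathrm{A2})$ $\rho\prec\kappa_{\Ad u}$ for some F\o lner sequence $u$ for $\rho$.
\end{df}

We will see in Lemma \ref{lem:trace} that, given (A1), condition (A2) holds whenever the C$^*$-algebra $C^*_\rho(G)$ generated by $\rho(G)$ has a faithful amenable trace.

\begin{thm}\label{thm:class}
Let $G$ be a countable group.\\
$(1)$ Let $\alpha$ and $\beta$ be strongly self-absorbing actions of $G$ on $R$. Then $\beta$ absorbs $\alpha$ if and only if $\kappa_\alpha\prec\kappa_\beta$. The actions are cocycle conjugate if and only if they are outer conjugate, if and only if $\kappa_\alpha\sim\kappa_\beta$.\\
$(2)$ An action $\alpha$ on $R$ is weakly compact if and only if $(\alpha\otimes\id_R)^{\otimes\infty}$ is strongly self-absorbing.\\
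$(3)$ A representation $\rho$ on a separable Hilbert space is weakly equivalent to the Koopman representation of a strongly self-absorbing action if and only if it is admissible.
\end{thm}

Theorem \ref{thm:absorb} and parts (1), (2) of Theorem \ref{thm:class} are proved in \S \ref{sec:class}. Part (3) is proved in \S \ref{sec:model}.

\section{Preparation on central sequences}\label{sec:central}

We first isolate the permanence properties that we need.

\begin{df}
A class $\cE$ of $G$-algebras approximates a $G$-algebra $P$ if, for any self-adjoint $x_1,\dots,x_r\in P$, there are $P_k\in\cE$ and self-adjoint $x_i^{(k)}\in P_k$ such that the moments of the family $(g\cdot x_i^{(k)})_{g,i}$ converge to those of $(g\cdot x_i)_{g,i}$. The class $\cE$ is closed if it is stable under tensor products and contains every $G$-algebra which it approximates.
\end{df}

We can always arrange $\|x_i^{(k)}\|\le\|x_i\|$ by cutting off the spectrum. Indeed, since the distribution of $x_i$ has compact support, the cut-off changes $x_i^{(k)}$ by a sequence tending to $0$ in every $L^p$-norm with $p<\infty$. Hence $\cE$ approximates $P$ if and only if $P$ embeds equivariantly into an ultraproduct of members of $\cE$, and it is enough to test elements of a generating set. In particular, a closed class is stable under passing to invariant subalgebras and countable tensor products.

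For an action $\beta$ on a II$_1$ factor $M$ with separable predual, let $\cE(\beta)$ be the class of $G$-algebras which embed equivariantly into $M_\omega$. The next lemma is a form of the reindexation arguments in \cite{McD}, \cite{Ocn}.

\begin{lem}\label{lem:closed}
$(1)$ The class $\cE(\beta)$ is closed.\\
$(2)$ If a closed class contains a non-commutative algebra with the trivial action, then it contains $R_0$.
\end{lem}
\textbf{Proof.}
(1) By a diagonal argument, $P\in\cE(\beta)$ if and only if the following holds. Given self-adjoint $x_i\in P$, finitely many moments of $(g\cdot x_i)$, a finite set $F\subset M$ and $\ve>0$, there are self-adjoint $y_i\in M$ with $\|y_i\|\le\|x_i\|$ which match these moments and commute with $F$ up to $\ve$. This condition passes to approximated algebras.

Let $P,Q\in\cE(\beta)$. Choose $y_i\in M$ as above for $P$, and embed $Q$ into $M_\omega$. The algebras $M$ and $M_\omega$ commute, and $\tau(yz)=\tau(y)\tau(z)$ for $y\in M$, $z\in M_\omega$ because $M$ is a factor. Hence the $y_i$, together with suitable coordinates of elements of $Q$, satisfy the condition for $P\otimes Q$.

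(2) The algebra has a partial isometry $s\ne0$ with $s^2=0$. So the class contains $M_2(\mathbb C)$ or $M_2(\mathbb C)\oplus\mathbb C$. If $e$ is the unit of the summand $M_2(\mathbb C)$, then
\[
x\mapsto\sum_{n\ge0}(1-e)^{\otimes n}\otimes x\otimes1\otimes\cdots
\]
embeds $M_2(\mathbb C)$ unitally into the infinite tensor power. Thus the class contains $M_2(\mathbb C)^{\otimes\infty}=R_0$. \hfill$\Box$

\medskip

Let $\rho$ be a unitary representation on a separable Hilbert space, and $H$ the space of $\rho^\infty$. Regard $H$ also as a real Hilbert space with the inner product $\mathrm{Re}\langle\cdot,\cdot\rangle$. We associate two $G$-algebras with it.

The Clifford algebra $\Cl(\rho)\cong R$ is generated by self-adjoint elements $c(\xi)$, real linear in $\xi\in H$, with $c(\xi)^2=\|\xi\|^2$. The free Gaussian algebra $\cF(\rho)$ is generated by Voiculescu's semicircular elements $s(\xi)$, with $\tau(s(\xi)^2)=\|\xi\|^2$ \cite{VDN}. On both, $G$ acts by moving $\xi$. The map
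\[
Z(\xi)=\bigl(s(\xi)-is(i\xi)\bigr)/\sqrt2
\]
is complex linear, equivariant and isometric from $H$ into $L^2(\cF(\rho))$. It sends orthonormal families to $*$-free families of standard circular elements. Since $H\cong H^{\oplus\infty}$, we can take as many copies $Z_j$ of $Z$ as we need, defined by mutually orthogonal copies of $H$.

\begin{lem}\label{lem:clt}
Let $\cE$ be a closed class containing $R_0$ and $(P,\sigma)$, and let $\rho\prec\kappa_\sigma$. Then $\Cl(\rho)$ and $\cF(\rho)$ belong to $\cE$.
\end{lem}
\textbf{Proof.}
Replace $P$ by $P\otimes R_0$. Then the real representation on $L^2(P)_{\mathrm{sa}}$ is isomorphic to the realification of $\kappa_\sigma^\infty$. Take anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_m\in R_0$. For self-adjoint $x\in P$, put
\[
y_m(x)=m^{-1/2}\sum_{i=1}^m\gamma_i\otimes x^{(i)}\in R_0\otimes P^{\otimes m},
\]
where $x^{(i)}$ is $x$ in the $i$-th position. The map $y_m$ is real linear and equivariant, and $y_m(x)^2=m^{-1}\sum_i(x^2)^{(i)}$. Hence $\|y_m(x)\|\le\|x\|$ and $\|y_m(x)^2-\tau(x^2)\|_2\to0$. In the ultraproduct these elements satisfy the Clifford relations. As the Clifford C$^*$-algebra has a unique trace, the Clifford algebra of $L^2(P)_{\mathrm{sa}}$ belongs to $\cE$.

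By Wick's formula, a moment of Clifford generators is a sum over pairings of products of inner products, each pairing having the sign $(-1)^{\text{crossings}}$. Since $\rho\prec\kappa_\sigma$, the real inner products between translates of finitely many vectors of $H$ can be approximated in $L^2(P)_{\mathrm{sa}}$. Hence $\Cl(\rho)\in\cE$.

Next put $z(\xi)=(c(\xi)-ic(i\xi))/\sqrt2$. These elements have the same covariances as the $Z(\xi)$. With $N^2$ orthogonal copies $z_{ab}$ of $z$, define
\[
Z^N(\xi)=N^{-1/2}\sum_{a,b=1}^Ne_{ab}\otimes z_{ab}(\xi)\in M_N(\mathbb C)\otimes\Cl(\rho).
\]
This map is equivariant. Its $*$-moments are given by the genus expansion for complex Gaussian matrices, with the additional signs. A crossing pairing contributes $O(N^{-2})$, and a non-crossing pairing has sign $+1$. So the $*$-moments converge to those of the $Z(\xi)$, and $\cF(\rho)\in\cE$. \hfill$\Box$

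\medskip

The following lemma produces unitaries out of random sums.

\begin{lem}\label{lem:circular}
For each $k$, let $(d_{k,j})_j$ be a finite family in a finite von Neumann algebra $A_k$, and $(z_{k,j})_j$ a $*$-free standard circular family in $\cF=\cF(\rho)$. Assume
\[
\Bigl\|\sum_jd_{k,j}d_{k,j}^*-1\Bigr\|_1\to0,\qquad\Bigl\|\sum_jd_{k,j}^*d_{k,j}-1\Bigr\|_1\to0 .
\]
Put $a_k=\sum_jd_{k,j}\otimes z_{k,j}$. Then there is a bounded sequence $a_k'$ with $\|a_k-a_k'\|_2\to0$ which defines a circular element of $\prod_\omega(A_k\otimes\cF)$. In particular, the polar part of this element is a unitary.
\end{lem}
\textbf{Proof.}
We suppress $k$. Put $p=\sum d_jd_j^*$, $q=\sum d_j^*d_j$, $s=\max(p,1)^{-1/2}$, $t=\max(q,1)^{-1/2}$ and $d_j'=sd_jt$. Then $p'=\sum d_j'd_j'^*\le1$ and $q'=\sum d_j'^*d_j'\le1$. Since $(1-s)^2p\le|p-1|$ and $(1-t)^2q\le|q-1|$, we have
\[
\Bigl(\sum_j\|d_j-d_j'\|_2^2\Bigr)^{1/2}\le\|p-1\|_1^{1/2}+\|q-1\|_1^{1/2}.
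\]
Thus $a'=\sum d'_j\otimes z_j$ satisfies $\|a-a'\|_2\to0$, and $p',q'\to1$ in $\|\cdot\|_1$. On the full Fock space, $z_j=\ell_j+\ell_j'^*$ for isometries $\ell_j,\ell_j'$ with mutually orthogonal ranges. Hence $\|a'\|\le\|q'\|^{1/2}+\|p'\|^{1/2}\le2$.

A $*$-moment of $a'$ is a sum over the non-crossing pairings which pair each $a'$ with an $a'^*$. The term of a pairing is the trace of an element obtained from $1$ by taking products and applying the maps $x\mapsto\sum d_j'xd_j'^*$ and $x\mapsto\sum d_j'^*xd_j'$. These maps are contractive for $\|\cdot\|$ and $\|\cdot\|_1$, and send $1$ to $p'$ and $q'$. So each term tends to $1$, and the limit is circular. A circular element has trivial kernel, which gives the last claim. \hfill$\Box$

\medskip

Finally we recall the one-sided intertwining argument \cite{McD}, \cite{SzWo}. We identify $M$ and $R$ with their images in $M\otimes R$.

\begin{lem}\label{lem:intertwine}
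The action $\beta$ absorbs $\alpha$ if and only if the following holds.

$(*)$ For finite sets $F\subset M$, $F'\subset R$, $S\subset G$ and $\ve>0$, there is a unitary $v\in M\otimes R$ such that
\[
\|[v,y]\|_2<\ve,\quad\dist(v^*xv,M)<\ve,\quad\|g\cdot v-v\|_2<\ve\qquad(y\in F,\ x\in F',\ g\in S).
\]
In this case, for every $\|\cdot\|_2$-separable set $X\subset(M\otimes R)^\omega$ there is a $G$-fixed unitary $v\in M'\cap(M\otimes R)^\omega$ with $v^*Xv\subset M^\omega$.
\end{lem}
\textbf{Proof.}
If $\beta$ absorbs $\alpha$, take $v=W_k^*W_l$, first with $k$ large and then with $l$ large. The first and third estimates follow from the existence of the limits in Definition \ref{df:absorb}. The second follows from $W_l^*zW_l\to\Theta^{-1}(z)$, applied to $z=W_kxW_k^*$.

Assume $(*)$. Approximating by sums of elementary tensors, we see that $(*)$ holds for all finite $F'\subset M\otimes R$. Applying this coordinatewise gives the last assertion.

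Take $\|\cdot\|_2$-dense sequences $(y_i)$ in $M$ and $(z_i)$ in $M\otimes R$, and finite sets $S_k$ increasing to $G$. Inductively choose unitaries $v_k$ and elements $y_{ki}\in M$, $i\le k$, such that, with $W_k=v_1\cdots v_k$, all of
\[
\|W_k^*z_iW_k-y_{ki}\|_2,\quad\|[v_k,y_i]\|_2\ \ (i\le k),\qquad\|[v_k,y_{li}]\|_2\ \ (i\le l<k),
\]
and $\|g\cdot v_k-v_k\|_2$ for $g\in S_k$, are less than $2^{-k}$. Then both limits in Definition \ref{df:absorb} exist. The embedding $\Theta$ satisfies $\|\Theta(y_{ki})-z_i\|_2\le2^{1-k}$, so it is surjective. \hfill$\Box$

\section{Classification}\label{sec:class}

We first turn weak compactness into finite dimensional estimates. Let $J$ be the canonical conjugation of $L^2(R)$. The following argument is that of \cite[\S 3]{OzPo}.

\begin{lem}\label{lem:twosided}
Let $\alpha$ be weakly compact. Then $B(L^2(R))$ has a state $\varphi$ whose centralizer contains $R$, $JRJ$ and $\kappa_\alpha(G)$. It satisfies $\varphi(yJz^*J)=\tau(y)\tau(z)$ for $y,z\in R$.
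\end{lem}
\textbf{Proof.}
By Day's convexity argument and the Powers-St\o rmer inequality, there is a net of Hilbert-Schmidt operators of norm one which almost commute with $U(R)\cup\kappa_\alpha(G)$. Regard them as vectors of $L^2(R\otimes\bar R)$. They are almost invariant under $\alpha\otimes\bar\alpha$ and under left multiplication by $u\otimes\bar u$, $u\in U(R)$.

Replace each vector by the positive vector defining the same state on $R\otimes\bar R$. Both properties persist, the first by the Powers-St\o rmer inequality. The new vectors $\eta$ are self-adjoint, so they are also almost invariant under right multiplication by $u\otimes\bar u$. Hence a limit point of the states $T\mapsto\langle(T\otimes1)\eta,\eta\rangle$ has the required centralizer.

For $z\ge0$, the functional $y\mapsto\varphi(yJzJ)$ is positive and tracial, and so is $z\mapsto\varphi(Jz^*J)$. The formula follows because $R$ has a unique tracial state. \hfill$\Box$

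\begin{lem}\label{lem:folner}
Let $\alpha$ be weakly compact. Let $F\subset U(R)$, $Y\subset R$ and $S\subset G$ be finite, and $\ve>0$.\\
$(1)$ There is a finite rank operator $h=\sum_t\lambda_t\langle\cdot,\zeta_t\rangle\zeta_t$, where the $\zeta_t\in R$ are orthonormal and the $\lambda_t$ are positive rationals of sum $1$, such that
\begin{align*}
&\|uhu^*-h\|_{\Tr}<\ve\quad(u\in F\cup\kappa_\alpha(S)),\qquad\Bigl\|\sum_t\lambda_t\zeta_t\zeta_t^*-1\Bigr\|_1<\ve,\\
&\Bigl\|\sum_t\lambda_t\zeta_t^*y\zeta_t-\tau(y)1\Bigr\|_1<\ve\quad(y\in Y).
\end{align*}
$(2)$ There are $m$ and orthonormal vectors $\xi_i=(\xi_{il})_l\in R^{\oplus m}\subset L^2(R)^{\oplus m}$, $1\le i\le n$, such that the projection $p$ onto their span satisfies
\[
\|(1-p)u^{\oplus m}p\|_{\HS}\le\ve\sqrt n\quad(u\in F\cup\kappa_\alpha(S)),\qquad\Bigl\|\frac1n\sum_{i,l}\xi_{il}\xi_{il}^*-1\Bigr\|_1<\ve .
\]
\end{lem}
\textbf{Proof.}
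(1) For a density operator $h$, define $L(h),L_y(h)\in L^1(R)$ by
\[
\tau(L(h)z)=\Tr(hz),\qquad\tau(L_y(h)z)=\Tr(hyJz^*J),\qquad z\in R.
\]
For $h$ as in the statement, these are the two sums which appear there. Take a net of density operators converging to the state $\varphi$ of Lemma \ref{lem:twosided}. Along it, $uhu^*-h$, $L(h)-1$ and $L_y(h)-\tau(y)1$ tend weakly to $0$. By the Hahn-Banach theorem, some convex combination makes all of them small in norm. A small perturbation in $\|\cdot\|_{\Tr}$ gives the required form.

(2) Take $h$ from (1), with a tolerance $\ve'$. Let $n$ be a common denominator of the $\lambda_t$, and put $p_l=1_{[l/n,\infty)}(h)$ for $1\le l\le m=n\|h\|$. Then $h=n^{-1}\sum_lp_l$, and $p=\bigoplus_lp_l$ has rank $n$. For an orthonormal basis $(\xi_i)$ of its range, $n^{-1}\sum_{i,l}\xi_{il}\xi_{il}^*=L(h)$. Connes' inequality for spectral projections \cite[Lemma 1.2.6]{Co-inj} and the Powers-St\o rmer inequality give
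\[
\frac1n\sum_l\|up_lu^*-p_l\|_{\HS}^2\le2\|uh^{1/2}u^*-h^{1/2}\|_{\HS}\le2\sqrt{\ve'} .
\]
It remains to take $\ve'$ small. \hfill$\Box$

\begin{lem}\label{lem:tensor}
The trivial action on $R$ is weakly compact. A countable tensor product of actions on $R$ is weakly compact if and only if each factor is.
\end{lem}
\textbf{Proof.}
The first claim is the injectivity of $R$. A state for a tensor product restricts to a state for each factor. Conversely, take operators as in Lemma \ref{lem:folner}(1) for the first $k$ factors, with tolerance $k^{-2}$ and increasing finite sets. Tensor them with the projection onto the trace vector of the remaining factors. A limit state $\varphi$ is $G$-invariant, restricts to $\tau$, and has a weakly dense $*$-subalgebra in its centralizer. Since $|\varphi([x,T])|\le2\|x\|_2\|T\|$, the whole factor is in the centralizer. \hfill$\Box$

\medskip

In the next two statements, matrix algebras carry the trivial action and are embedded unitally in $R_0$.

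\begin{lem}\label{lem:coboundary}
Let $u$ be a F\o lner sequence for $\rho$, of sizes $n_k$. There is a unitary $w\in\prod_\omega(M_{n_k}(\mathbb C)\otimes\cF(\rho))$ such that $g\cdot w=u_g^*w$ for all $g\in G$.
\end{lem}
\textbf{Proof.}
Let $\xi_1,\dots,\xi_n$ define the $k$-th compression, and put
\[
y_k=n^{-1/2}\sum_{i,j=1}^ne_{ij}\otimes Z_j(\xi_i)^* .
\]
The $(i,j)$ entry of $g\cdot y_k-u_g^{(k)*}y_k$ is $n^{-1/2}Z_j((1-p)\rho^\infty(g)\xi_i)^*$. By (\ref{eq:defect}),
\[
\|g\cdot y_k-u_g^{(k)*}y_k\|_2^2=1-\|u_g^{(k)}\|_2^2\to0 .
\]
By Lemma \ref{lem:circular}, $(y_k)$ defines a circular element $y$, and $g\cdot y=u_g^*y$. Let $w$ be its polar part. \hfill$\Box$

\medskip

We come to the central construction.

\begin{prop}\label{prop:main}
Let $\alpha$ be weakly compact, and put $\cD=R_0\otimes\cF(\kappa_\alpha)$.\\
$(1)$ There are a F\o lner sequence $u$ for $\kappa_\alpha$ and an embedding $\pi:R\to\prod_\omega M_{n_k}(\mathbb C)$ with $\pi\circ\alpha_g=\Ad u_g\circ\pi$.\\
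$(2)$ There is a $G$-fixed unitary $v\in(R\otimes\cD)^\omega$ with $v^*(R\otimes1)v\subset\cD^\omega$.
\end{prop}
\textbf{Proof.}
Fix finite sets $F\subset U(R)$, $S\subset G$ and $\ve>0$. Take $\xi_1,\dots,\xi_n\in R^{\oplus m}$ as in Lemma \ref{lem:folner}(2). Let $\pi(x),u_g\in M_n(\mathbb C)$ be the matrices of the compressions of $x\in R$ and $\kappa_\alpha(g)$ to their span.

\smallskip
\noindent\emph{Step 1. Small intertwiners.}
For $1\le j\le n$ and $1\le l\le m$, put
\[
c_{jl}=n^{-1/2}\sum_i\xi_{il}\otimes e_{ji}\in R\otimes M_n(\mathbb C).
\]
Then $xc_{jl}-c_{jl}\pi(x)=n^{-1/2}\sum_i((1-p)x\xi_i)_l\otimes e_{ji}$, and there is a similar formula for $g\cdot c_{jl}-c_{jl}u_g$. Since the trace of $M_n(\mathbb C)$ is normalized, we get
\begin{equation}\label{eq:small}
\sum_{j,l}\|xc_{jl}-c_{jl}\pi(x)\|_2^2\le\ve^2,\qquad\sum_{j,l}\|g\cdot c_{jl}-c_{jl}u_g\|_2^2\le\ve^2
\end{equation}
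for $x\in F$ and $g\in S$. Moreover,
\[
\sum_{j,l}c_{jl}c_{jl}^*=\Bigl(\frac1n\sum_{i,l}\xi_{il}\xi_{il}^*\Bigr)\otimes1,\qquad q:=\sum_{j,l}c_{jl}^*c_{jl}=\sum_{l,i,i'}\xi_{il}^*\xi_{i'l}\otimes e_{ii'} .
\]
The first sum is within $\ve$ of $1$ in $\|\cdot\|_1$. The element $q$ need not be close to $1$, but orthonormality gives $(\tau\otimes\id)(q)=1$.

\smallskip
\noindent\emph{Step 2. An almost invariant random sum.}
Apply Lemma \ref{lem:folner}(1) with $Y$ the set of entries of $q$, and with a tolerance $\ve'$ to be chosen after the $c_{jl}$. Put $L=\sum_t\lambda_t\zeta_t\zeta_t^*$. With mutually orthogonal copies $Z_{jl}$ of $Z$, define elements of $R\otimes M_n(\mathbb C)\otimes\cF(\kappa_\alpha)$ by
\[
b_{jl}=\sum_t\lambda_t^{1/2}\,\zeta_t\otimes1\otimes Z_{jl}(\zeta_t)^*,\qquad a=\sum_{j,l}c_{jl}b_{jl}.
\]
The map $\langle\cdot,\zeta'\rangle\zeta\mapsto\zeta\otimes1\otimes Z_{jl}(\zeta')^*$ is an equivariant isometry on Hilbert-Schmidt operators, and it sends $h^{1/2}$ to $b_{jl}$. Therefore
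\begin{equation}\label{eq:binv}
\|g\cdot b_{jl}-b_{jl}\|_2=\|\kappa_\alpha(g)h^{1/2}\kappa_\alpha(g)^*-h^{1/2}\|_{\HS}\le\sqrt{\ve'},\qquad g\in S .
\end{equation}
For any $f_{jl}\in R\otimes M_n(\mathbb C)$, we have
\begin{equation}\label{eq:bnorm}
\Bigl\|\sum_{j,l}f_{jl}b_{jl}\Bigr\|_2^2=\sum_{j,l}\tau(f_{jl}Lf_{jl}^*)\le\sum_{j,l}\|f_{jl}\|_2^2+\ve'\sum_{j,l}\|f_{jl}\|^2 .
\end{equation}
The $b_{jl}$ commute with $M_n(\mathbb C)$. Hence
\begin{align*}
xa-a\pi(x)&=\sum(xc_{jl}-c_{jl}\pi(x))b_{jl},\\
g\cdot a-au_g&=\sum(g\cdot c_{jl}-c_{jl}u_g)b_{jl}+\sum(g\cdot c_{jl})(g\cdot b_{jl}-b_{jl}).
\end{align*}
By (\ref{eq:small}), (\ref{eq:binv}) and (\ref{eq:bnorm}), for small $\ve'$ we obtain
\begin{equation}\label{eq:a}
\|xa-a\pi(x)\|_2\le2\ve,\qquad\|g\cdot a-au_g\|_2\le2\ve\qquad(x\in F,\ g\in S).
\end{equation}

The element $a$ is a sum of the $*$-free circular elements $Z_{jl}(\zeta_t)^*$ with coefficients $d_{jlt}=\lambda_t^{1/2}c_{jl}(\zeta_t\otimes1)$. These satisfy
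\[
\sum d_{jlt}d_{jlt}^*=\sum_{j,l}c_{jl}Lc_{jl}^*,\qquad\sum d_{jlt}^*d_{jlt}=\sum_t\lambda_t(\zeta_t^*\otimes1)q(\zeta_t\otimes1).
\]
As $\ve'\to0$, these sums converge in $\|\cdot\|_1$ to $\sum c_{jl}c_{jl}^*$ and to $(\tau\otimes\id)(q)=1$. So we may assume that both are within $2\ve$ of $1$.

\smallskip
\noindent\emph{Step 3. Passing to the limit.}
Carry out Steps 1 and 2 for sequences $\ve_k\to0$, $S_k\nearrow G$ and $F_k\nearrow F_\infty$, where $F_\infty=F_\infty^*$ generates $R$. The compressions form a F\o lner sequence $u$. By Lemma \ref{lem:circular} and (\ref{eq:a}), we get a circular element $a\in(R\otimes\cD)^\omega$, and elements $\pi(x)\in\prod_\omega M_{n_k}(\mathbb C)$ with $\pi(x^*)=\pi(x)^*$, such that
\[
xa=a\pi(x)\quad(x\in F_\infty),\qquad g\cdot a=au_g\quad(g\in G).
\]
Thus $|a|$ commutes with $\pi(x)$, and the unitary polar part $v_0$ of $a$ satisfies
\[
v_0^*xv_0=\pi(x),\qquad g\cdot v_0=v_0u_g .
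\]
The first formula extends $\pi$ to an embedding of $R$ into $\prod_\omega M_{n_k}(\mathbb C)$. Applying $g$ to it gives $\pi(x)=u_g^*\pi(\alpha_g(x))u_g$. This proves (1).

Take $w\in\cD^\omega$ from Lemma \ref{lem:coboundary}, and put $v=v_0w$. Then $g\cdot v=v_0u_gu_g^*w=v$, and $v^*xv=w^*\pi(x)w\in\cD^\omega$ for $x\in R$. \hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:absorb}.}
Assume (i)--(iii). By (ii) and Lemma \ref{lem:closed}, the closed class $\cE(\beta)$ contains $R_0$. By (iii), it contains a $G$-algebra whose Koopman representation weakly contains $\kappa_\alpha$. Hence $\cD\in\cE(\beta)$ by Lemma \ref{lem:clt}.

By Proposition \ref{prop:main}, for given $F'$, $S$ and $\ve$ there is a unitary $v\in\cD\otimes R$ with $\|g\cdot v-v\|_2<\ve$ and $\dist(v^*xv,\cD)<\ve$ for $g\in S$, $x\in F'$. Embed
\[
\cD\otimes R\subset M_\omega\otimes R\subset M'\cap(M\otimes R)^\omega ,
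\]
and represent $v$ by a sequence of unitaries. A suitable coordinate satisfies $(*)$ of Lemma \ref{lem:intertwine}. So $\beta$ absorbs $\alpha$.

Conversely, assume that $\beta$ absorbs $\alpha$. By Lemma \ref{lem:intertwine}, there is a fixed unitary $v=(v_k)\in M'\cap(M\otimes R)^\omega$ with $v^*Rv\subset M^\omega$. Then $\theta(x)=v^*xv$ is an equivariant embedding of $R$ into $M_\omega$. This gives (iii).

Regard $v_k$ as a vector of $L^2(M)\otimes L^2(R)$, and put
\[
\varphi(T)=\lim_{k\to\omega}\langle(1\otimes T)v_k,v_k\rangle,\qquad T\in B(L^2(R)).
\]
Since $v$ is fixed, $\varphi$ is invariant under $\Ad\kappa_\alpha(g)$. For $x\in U(R)$ we have $xv=v\theta(x)$, and right multiplication by a unitary of $M$ commutes with $1\otimes T$. So $\varphi$ is invariant under $\Ad x$. This gives (i).

Finally, $v\notin M^\omega$, since otherwise $R\subset M^\omega$. By Lemma \ref{lem:intertwine}, there is a fixed unitary $v'$ commuting with $M$ such that $v'^*vv'\in M^\omega$. In particular $v$ and $v'$ do not commute. A third application of the lemma conjugates both of them into $(M_\omega)^G$. This gives (ii). \hfill$\Box$

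\medskip
\noindent\textbf{Proof of Theorem \ref{thm:class}(1), (2).}
(1) By Theorem \ref{thm:absorb}, a strongly self-absorbing action $\alpha$ is weakly compact, satisfies (ii), and has $\kappa_\alpha\sim\kappa_{\alpha_\omega}$. The same holds for $\beta$. Hence, by Theorem \ref{thm:absorb} again, $\beta$ absorbs $\alpha$ if and only if $\kappa_\alpha\prec\kappa_\beta$. If $\kappa_\alpha\sim\kappa_\beta$, then both $\alpha$ and $\beta$ are cocycle conjugate to $\alpha\otimes\beta$. If $\alpha$ and $\beta$ are outer conjugate, then $\alpha_\omega$ and $\beta_\omega$ are conjugate, and so $\kappa_\alpha\sim\kappa_\beta$.

(2) The action $\delta=(\alpha\otimes\id_R)^{\otimes\infty}$ is conjugate to $\delta^{\otimes\infty}$, so it embeds equivariantly into its central sequence algebra. Thus (ii) and (iii) hold for the pair $(\delta,\delta)$. By Lemma \ref{lem:tensor}, (i) holds if and only if $\alpha$ is weakly compact. \hfill$\Box$

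\medskip
\noindent\textbf{Remark.}
A strongly self-absorbing action is outer modulo its kernel. Indeed, if $\alpha_g$ is inner, then $\kappa_{\alpha_\omega}(g)=1$, and hence $\kappa_\alpha(g)=1$.

\section{Construction of model actions}\label{sec:model}

\subsection{Realization of the invariant}

Let $\alpha$ be strongly self-absorbing. Then $\kappa_\alpha$ contains $1$ and is self-conjugate. Since $\cE(\alpha)$ is closed and contains $(R,\alpha)$, we have $\kappa_\alpha\otimes\kappa_\alpha\prec\kappa_{\alpha_\omega}\prec\kappa_\alpha$. Condition (A2) follows from Proposition \ref{prop:main}(1). So $\kappa_\alpha$ is admissible.

Admissibility depends only on the weak equivalence class. Indeed, if $\rho'\prec\rho$, then every compression of $\rho'$ is a pointwise limit of compressions of $\rho$, by the Gram-Schmidt process. This proves one direction of Theorem \ref{thm:class}(3).

For the converse, fix an admissible $\rho$. A F\o lner sequence gives only approximate representations, so we cannot simply take a product type action. We use a Baire category argument instead, starting from the action $\Delta$ on
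\[
(\Cl(\rho)\otimes R_0)^{\otimes\infty}\cong R .
\]
Compare \cite{KLP} for category arguments with Bogoliubov actions. The representation $\kappa_\Delta$ contains $\rho$, and it is a direct sum of subrepresentations of tensor products of $\rho$ and $\bar\rho$. Hence $\kappa_\Delta\sim\rho$ by (A1).

Let $\cA$ be the class of $G$-algebras which embed equivariantly into $(\prod_\omega M_{n_k}(\mathbb C),\Ad u)$ for some F\o lner sequence $u$ for $\rho$.

\begin{lem}\label{lem:classes}
We have $\cA=\cE(\Delta)$. This class contains $(R,\Delta)$ and $\cD=R_0\otimes\cF(\rho)$.
\end{lem}
\textbf{Proof.}
By a diagonal argument, $P\in\cA$ if and only if the following holds. Given self-adjoint $x_i\in P$, a finite set $S\subset G$, finitely many moments of $(g\cdot x_i)_{g\in S,i}$ and $\ve>0$, there are a compression $u$ of $\rho$ with $\|u_g\|_2>1-\ve$ on $S$, and self-adjoint matrices $y_i$ with $\|y_i\|\le\|x_i\|$, such that $(u_gy_iu_g^*)$ matches these moments up to $\ve$. This condition passes to approximated algebras.

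By (A1), tensor products of compressions of $\rho$, and the constant functions $1\in M_n(\mathbb C)$, are pointwise limits of compressions of $\rho$. So $\cA$ is closed and contains $R_0$. By (A2) and Lemma \ref{lem:clt}, it contains $\Cl(\rho)$, and hence $(R,\Delta)$. Therefore $\cE(\Delta)\subset\cA$.

The closed class $\cE(\Delta)$ contains $(R,\Delta)$, because $\Delta$ is an infinite tensor power. By Lemma \ref{lem:clt}, it contains $\cD$. If $u$ is a F\o lner sequence and $w$ is as in Lemma \ref{lem:coboundary}, then $z\mapsto w^*zw$ is an equivariant embedding of $(\prod_\omega M_{n_k}(\mathbb C),\Ad u)$ into $\cD^\omega$. So $\cA\subset\cE(\Delta)$. \hfill$\Box$

\medskip

Give $\Hom(G,\Aut(R))$ the Polish topology of pointwise $\|\cdot\|_2$-convergence, and put
\[
\cX_\rho=\{\alpha\in\Hom(G,\Aut(R))\mid(R,\alpha)\in\cA\}.
\]
This set is closed, since $\cA$ is a closed class. It contains all conjugates of $\Delta$, and $\kappa_\alpha\prec\rho$ for every $\alpha\in\cX_\rho$.

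\begin{lem}\label{lem:dense}
Let $\alpha\in\cX_\rho$, let $B\subset R$ be a finite dimensional subfactor, $S\subset G$ finite and $\ve>0$. There are a conjugate $\alpha'$ of $\Delta$ and a finite dimensional subfactor $D\supset B$ such that, for $g\in S$,
\[
\sup_{x\in(B)_1}\|\alpha'_g(x)-\alpha_g(x)\|_2<\ve,\qquad\sup_{z\in(D)_1}\dist(\alpha'_g(z),D)<\ve .
\]
\end{lem}
\textbf{Proof.}
Choose a finite dimensional subfactor $B_1\supset B$, with conditional expectation $E$, such that $\|\alpha_g(x)-E\alpha_g(x)\|_2<\ve/2$ for $x\in(B)_1$ and $g\in S$. Embed $(R,\alpha)$ into $(\prod_\omega M_{n_k}(\mathbb C),\Ad u)$. After taking multiples of the compressions, we may assume that the size of $B_1$ divides $n_k$. Then the embedding of $B_1$ lifts to unital homomorphisms $\psi_k:B_1\to M_{n_k}(\mathbb C)$.

Represent the unitary $w$ of Lemma \ref{lem:coboundary} by unitaries $w_k$, and define $\iota_k:M_{n_k}(\mathbb C)\to\cD$ by $\iota_k(z)=w_k^*zw_k$. For $\|z\|\le1$,
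\[
\|g\cdot\iota_k(z)-\iota_k(u^{(k)}_gzu_g^{(k)*})\|_2\le2\|g\cdot w_k-u_g^{(k)*}w_k\|_2,
\]
and the right side tends to $0$ along $\omega$. So for a suitable $k$, the matrix algebra $D_0=\iota_k(M_{n_k}(\mathbb C))$ and the map $\psi=\iota_k\psi_k:B_1\to D_0$ satisfy
\[
\sup_{x\in(B)_1}\|g\cdot\psi(x)-\psi(E\alpha_g(x))\|_2<\ve/2,\qquad\sup_{z\in(D_0)_1}\dist(g\cdot z,D_0)<\ve
\]
for $g\in S$.

By Lemma \ref{lem:classes}, $\cD$ embeds equivariantly into the ultrapower of $(R,\Delta)$. The embedding of $D_0$ lifts to unital embeddings into $R$. As $(D_0)_1$ is compact, we can therefore obtain the same inequalities with $D_0\subset R$ and with the action $\Delta$. Extend $\psi$ to an automorphism of $R$, and put $\alpha'_g=\psi^{-1}\Delta_g\psi$ and $D=\psi^{-1}(D_0)$. \hfill$\Box$

\medskip

The next theorem completes the proof of Theorem \ref{thm:class}.

\begin{thm}\label{thm:generic}
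Let $\rho$ be admissible. The strongly self-absorbing actions $\alpha$ with $\kappa_\alpha\sim\rho$ form a comeager subset of $\cX_\rho$.
\end{thm}
\textbf{Proof.}
Consider the following conditions on $\alpha\in\cX_\rho$.

(B1) For finite sets $F\subset R$, $S\subset G$ and $\ve>0$, there is a finite dimensional subfactor $D$ with $\dist(x,D)<\ve$ for $x\in F$ and $\sup_{z\in(D)_1}\dist(\alpha_g(z),D)<\ve$ for $g\in S$.

(B2) $(R,\Delta)\in\cE(\alpha)$.

Each is a countable intersection of open conditions; for (B2), use the criterion in the proof of Lemma \ref{lem:closed}. The open conditions in (B1) are dense by Lemma \ref{lem:dense}. Condition (B2) holds for all conjugates of $\Delta$, which are dense by the same lemma. So (B1) and (B2) hold on a comeager set.

Condition (B1) implies weak compactness. To see this, let $e_D$ be the projection of $L^2(R)$ onto $D$, and put $\varphi_D=\Tr(e_D\,\cdot\,)/\dim D$. The centralizer of $\varphi_D$ contains $D$. Using an orthonormal basis of $D$ consisting of unitaries, we see that $\varphi_D|_R=\tau$ and
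\[
\|\kappa_\alpha(g)e_D\kappa_\alpha(g)^*-e_D\|_{\HS}^2\le2\ve^2\dim D,\qquad g\in S.
\]
Also $|\varphi_D([x,T])|\le2\|T\|\dist(x,D)$ for $x\in R$. Hence a limit point of the states $\varphi_D$ satisfies Definition \ref{df:wc}.

Condition (B2) gives $R_0\in\cE(\alpha)$ and $\kappa_\alpha\prec\rho\prec\kappa_{\alpha_\omega}\prec\kappa_\alpha$. By Theorem \ref{thm:absorb}, $\alpha$ is strongly self-absorbing, and $\kappa_\alpha\sim\rho$. \hfill$\Box$

\medskip
\noindent\textbf{Remark.}
It follows that every strongly self-absorbing action is cocycle conjugate to an action satisfying (B1). By Theorem \ref{thm:class}(2), the weakly compact actions are exactly the tensor factors of cocycle perturbations of actions satisfying (B1). This is an equivariant form of the equivalence of injectivity and hyperfiniteness.

\subsection{Examples}

Recall that a trace on $C^*_\rho(G)$ is \emph{amenable} if it extends to a state on the algebra of all bounded operators which is invariant under $\Ad\rho(G)$ \cite{BO}.

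\begin{lem}\label{lem:trace}
If $\rho$ satisfies {\upshape(A1)} and $C^*_\rho(G)$ has a faithful amenable trace $\tau_0$, then $\rho$ is admissible.
\end{lem}
\textbf{Proof.}
The proof of Lemma \ref{lem:folner}, applied to an invariant extension of $\tau_0$, gives a F\o lner sequence $u$ with $\tau(u_g)=\tau_0(\rho(g))$. Since $1\prec\rho$, the block diagonal homomorphism $u\oplus1$, with blocks of equal size, is also defined by a F\o lner sequence for $\rho$. On the upper right corner, $\Ad(u_g\oplus1)$ is left multiplication by $u_g$. So $\kappa_{\Ad(u\oplus1)}$ contains the GNS representation of $\tau_0$, which is faithful on $C^*_\rho(G)$. \hfill$\Box$

\medskip

We first compare with the amenable case. Let $\rho$ satisfy (A1) and have kernel $N$. There is a normalized coefficient $f$ of $1\oplus\rho^\infty$ with $|f|<1$ outside $N$. Its powers converge to $1_N$, so the regular representation $\lambda_{G/N}$ is weakly contained in $\rho$. If $G$ is amenable, it follows that the admissible classes are exactly those of the $\lambda_{G/N}$.

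Let $\alpha$ be an outer action of an amenable group on $R$. It is weakly compact by the fixed point property. It satisfies (ii) because it splits off the trivial action \cite{Ocn}, \cite[Theorem A]{SzWo}. The representation $\kappa_{\alpha_\omega}$ satisfies (A1) by Lemma \ref{lem:closed}, and has trivial kernel because centrally trivial automorphisms of $R$ are inner \cite{Co-outer}. Hence $\kappa_\alpha\sim\lambda_G\sim\kappa_{\alpha_\omega}$. Thus $\alpha$ is strongly self-absorbing, and Theorem \ref{thm:class}(1) gives Ocneanu's uniqueness theorem.

Now let $G$ be arbitrary. A \emph{compactification} of $G$ is a homomorphism with dense range into a compact metrizable group $K$. We regard $\widehat K$ as a subset of the unitary dual $\widehat G$. Define the product type action
\[
\delta^K_g=\bigotimes_{n\in\mathbb N}\bigotimes_{\pi\in\widehat K}\Ad(1\oplus\pi(g)).
\]
It satisfies (B1), is an infinite tensor power, and has the trivial action as a tensor factor. So it is strongly self-absorbing. Its invariant is the class of $\bigoplus_{\pi\in\widehat K}\pi$.

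\begin{cor}\label{cor:compact}
$(1)$ The actions $\delta^K$ and $\delta^L$ are cocycle conjugate if and only if $\widehat K$ and $\widehat L$ have the same closure in $\widehat G$.\\
$(2)$ If $G$ has property {\upshape(T)}, then $K\mapsto\delta^K$ is a bijection from isomorphism classes of compactifications onto cocycle conjugacy classes of strongly self-absorbing actions.
\end{cor}
\textbf{Proof.}
(1) This is a special case of Theorem \ref{thm:class}(1).

(2) A finite dimensional irreducible representation of $G$ which is weakly contained in a representation is contained in it \cite[Theorem 1.2.5]{BHV}. So the closure of $\widehat K$ determines $\widehat K$, and hence $K$. This gives injectivity.

Let $\alpha$ be strongly self-absorbing. Let $R_c\subset R$ be the von Neumann subalgebra of elements with $\|\cdot\|_2$-precompact orbits. Its $L^2$-space is the closed span of the finite dimensional subrepresentations of $\kappa_\alpha$. Hence $(R\otimes R)^G\subset R_c\otimes R_c$.

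By Lemma \ref{lem:intertwine}, there is a fixed unitary $v\in(R\otimes R)^\omega$ with $v^*(1\otimes R)v\subset(R\otimes1)^\omega$. By property (T), $v$ belongs to $((R\otimes R)^G)^\omega$. Therefore $1\otimes R\subset(R\otimes R_c)^\omega$, that is, $R=R_c$. So the closure $K$ of $\alpha(G)$ in $\Aut(R)$ is compact. Since $\kappa_\alpha$ is a faithful self-conjugate representation of $K$, every $\pi\in\widehat K$ occurs in one of its tensor powers. By (A1), $\kappa_\alpha\sim\bigoplus_{\pi\in\widehat K}\pi$. Hence $\alpha$ is cocycle conjugate to $\delta^K$. \hfill$\Box$

\medskip

For free groups, very different compactifications give the same action.

\begin{cor}\label{cor:free}
Let $G$ be a free group of finite rank, and $K$ its profinite completion. The cocycle conjugacy class of $\delta^K$ is comeager in $\Hom(G,\Aut(R))$. It contains $\bigotimes_k\Ad\pi_k$ for every sequence $(\pi_k)$ of finite dimensional representations which is dense in $\Hom(G,U(n))$ for each $n$.
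\end{cor}
\textbf{Proof.}
By Lubotzky-Shalom \cite{LS}, $\widehat K$ is dense in $\widehat G$. So the invariant $\rho$ of $\delta^K$ weakly contains every representation. Consequently $\cX_\rho$ contains $\Ad\pi$ for every homomorphism $\pi$ of $G$ into the unitary group of a finite dimensional subfactor of $R$. These actions are dense, because $G$ is free and every automorphism of $R$ is approximately inner. Hence $\cX_\rho=\Hom(G,\Aut(R))$, and the first claim follows from Theorems \ref{thm:generic} and \ref{thm:class}(1).

The action $\alpha=\bigotimes_k\Ad\pi_k$ satisfies (B1). By density, $\cE(\alpha)$ contains $(M_n(\mathbb C),\Ad\pi)$ for every finite dimensional $\pi$, and hence $(R,\delta^K)$. Theorem \ref{thm:absorb} shows that $\alpha$ is strongly self-absorbing, with invariant $\rho$. \hfill$\Box$

\appendix
\section{Relation with the classification of $G$-kernels}

A $G$-kernel on $R$ is a homomorphism $\alpha:G\to\Out(R)$. It is \emph{free} if it is injective. For amenable groups, free kernels are classified up to outer conjugacy by their obstruction $\mathrm{Ob}(\alpha)\in H^3(G,\mathbb T)$ \cite{Ocn}; see \cite{M-groupoid} for all injective factors and for groupoids. We explain how this statement extends to free products.

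We call a kernel weakly compact if the group generated by a choice of lifts acts weakly compactly. The state of Lemma \ref{lem:twosided} is invariant under all inner automorphisms, so the choice of lifts does not matter. By Lemmas \ref{lem:twosided} and \ref{lem:tensor}, weak compactness is preserved by passing to the opposite kernel $\alpha^{\op}$ and by tensor products. A kernel with amenable range is weakly compact. Indeed, $\Out(R)$ acts on the non-empty compact convex set of states whose centralizer contains $R$ and $JRJ$.

Since $C^*(G)$ is separable, there are countably many strongly self-absorbing actions whose Koopman representations together weakly contain those of all the others. By Theorem \ref{thm:class}(2), their tensor product has a strongly self-absorbing infinite power $\delta^{\max}$ with the largest possible invariant. Theorems \ref{thm:absorb} and \ref{thm:class}(2) show that $\delta^{\max}$ absorbs every weakly compact action. We call a kernel $\alpha$ \emph{saturated} if it is outer conjugate to $\alpha\otimes\delta^{\max}$.

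\begin{thm}\label{thm:kernel}
Let $G$ be a free product of countably many countable amenable groups $G_i$. Then $\mathrm{Ob}$ is a bijection from the outer conjugacy classes of saturated weakly compact $G$-kernels on $R$ onto $H^3(G,\mathbb T)$. All these kernels are free.
\end{thm}
\textbf{Proof.}
The kernel of $G\to Q=\bigoplus_iG_i$ is a free group. Its derived series shows that $G$ is residually amenable. The Bernoulli shifts of the amenable quotients, with base $R$, are weakly compact and hence absorbed by $\delta^{\max}$. So $\delta^{\max}$ is faithful, and it is outer by the Remark in \S \ref{sec:class}. Thus saturated kernels are free.

Let $\alpha$ and $\beta$ be saturated and weakly compact, with the same obstruction. The free kernels $\alpha\otimes\beta^{\op}$ and $\beta^{\op}\otimes\beta$ have trivial obstruction. By Ocneanu's theorem that a free cocycle action of an amenable group on $R$ can be perturbed to an action \cite{Ocn}, their restrictions to each $G_i$ lift to actions. Hence they lift to actions of $G$. These actions are weakly compact, so $\delta^{\max}$ absorbs them. Up to outer conjugacy,
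\[
\alpha\cong\alpha\otimes\delta^{\max}\cong\alpha\otimes\beta^{\op}\otimes\beta\otimes\delta^{\max}\cong\beta\otimes\delta^{\max}\cong\beta .
\]

Finally, $H^3(G,\mathbb T)=\prod_iH^3(G_i,\mathbb T)$. Normalized 3-cocycles on the $G_i$ have a well defined product on $Q$, so every class of $G$ is pulled back from $Q$. Every class of $Q$ is the obstruction of a $Q$-kernel on $R$, by \cite{J-inv} or \cite[Theorem 6.8]{M-groupoid}. Its pull-back to $G$ has amenable range, and is therefore weakly compact. Tensoring it with $\delta^{\max}$ gives the required kernel. \hfill$\Box$

\medskip

For example, $\mathrm{PSL}_2(\mathbb Z)=\mathbb Z/2*\mathbb Z/3$ has exactly six saturated weakly compact kernels on $R$, up to outer conjugacy.

\end{document}
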